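\documentclass[twoside]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\oT}{\overline{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\GL}{\mathrm{GL}}
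\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\Dc}{D_{\mathrm{cris}}}
\newcommand{\Gac}{\Gamma^{\mathrm{ac}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ps}{\widetilde{(\pi,\sigma)}}

\title{Non-vanishing of anticyclotomic $p$-adic $L$-functions\\ of unitary groups for almost all $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Pi$ be a cuspidal representation of $\GL_N$ over an imaginary quadratic field which comes from a definite unitary group, has root number $+1$ and is not self-dual. Assume that its Galois representations are irreducible at a density one set of primes. We prove that, for $100\%$ of the split primes $p$ at which $\pm1$ is not a Satake parameter, there is an anticyclotomic character $\chi$ of conductor $p$ with $L(1/2,\Pi\otimes\chi)\neq0$. The rank, the weight and the order of vanishing of $L(s,\Pi)$ are arbitrary. It follows that the anticyclotomic $p$-adic $L$-function of a form on $U_{n+1}\times U_n$, and that of any Coleman family through it, is non-zero for these $p$ whenever the Rankin--Selberg product is a sum of such representations. For $U_3\times U_2$ this requires no unproved case of functoriality.
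\end{abstract}

\tableofcontents

\section{Introduction}

A $p$-adic $L$-function bounds a Selmer group only if it is not zero, and constructing it does not settle whether it is. One has to show that at least one of the interpolated complex $L$-values is non-zero. In the cyclotomic direction this can often be done with a critical value in the region of absolute convergence, as in \cite{DJR}. In the anticyclotomic direction every interpolated value is central, and there is no such shortcut.

More precisely, let $E$ be an imaginary quadratic field. Let $\pi\times\sigma$ be an automorphic representation of a product $U_{n+1}\times U_n$ of definite unitary groups, of weight $(\mu,\lambda)$ and with tempered base change $\pi_E\times\sigma_E$. Assume that $\Hom_{U_n(\Q_v)}(\pi_v\times\sigma_v,\C)\neq0$ for all $v$. For a split prime $p$ and a non-critical $p$-refinement $\ps$, Dimitrakopoulou \cite{Dim} constructs a distribution $\cL_p(\ps)$ on the anticyclotomic group $\Gac$ of conductor $p^\infty$. It interpolates square roots of the values $L(1/2,\pi\times(\sigma\otimes\chi))$. Under multiplicity one and test vector assumptions she extends it to a distribution $\cL_p(\Phi_\Omega)$ over a Coleman family. The ordinary case of minimal weight is due to Liu \cite{Liu}, who also formulates a non-vanishing conjecture. The divisibilities for Selmer groups in \cite{LTX,LiuEig} have content in the definite case only when the $p$-adic $L$-function is non-zero.

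For $n=1$, non-vanishing is the theorem of Vatsal and Cornut--Vatsal \cite{Vat,CV}, which rests on the equidistribution of CM points. In higher rank much less is known. For a general conjugate self-dual cuspidal representation of $\GL_N$, the existence of a single non-vanishing anticyclotomic twist, with no control on its conductor, was to our knowledge available only for $N\leq4$ \cite{JZ}. Analytic methods for Dirichlet twists stop at the same rank \cite{RY}.

We prove non-vanishing in every rank, with characters of prime conductor. The terms \emph{definite} and (Irr) below are defined in Section \ref{prelim}. The first says that $\Pi$ is regular and conjugate-symplectic and descends to a definite unitary group. The second says that its $\ell$-adic representations are irreducible for a density one set of $\ell$. This is expected always, and is known if $N\leq6$ or if $\Pi$ is square-integrable at a finite place. Given $\Pi_1,\dots,\Pi_r$, put
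$$\cP=\{p \text{ split in } E:\ \text{every } \Pi_i \text{ is unramified at } p \text{ and has no Satake parameter } \pm1 \text{ there}\}.$$
This set has positive density and contains all ordinary primes. It contains $100\%$ of the split primes if the projective monodromy groups are connected (Lemma \ref{setP}).

Our first main result is the following.

\begin{mainthm}\label{thm1}
Let $\Pi_1,\dots,\Pi_r$ be definite cuspidal representations of $\GL_{N_1}(\A_E),\dots,\GL_{N_r}(\A_E)$. Assume that each has root number $+1$, is not self-dual and satisfies \textup{(Irr)}. Let $B>0$. Then for every $p\in\cP$ outside a set of density zero there is a prime $\ell>B$ dividing $p-1$ such that
$$L(1/2,\Pi_1\otimes\chi)\cdots L(1/2,\Pi_r\otimes\chi)\neq0$$
for each of the $\ell-1$ anticyclotomic characters $\chi$ of conductor $p$ and order $\ell$.
\end{mainthm}

The proof is algebraic, and uses the $\ell$-adic representation $\rho$ of $\Pi=\Pi_i$ for all these auxiliary primes $\ell$ at once.

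In Section \ref{heights} we show that one prime $p\equiv1\bmod\ell$ suffices to kill the Selmer group of $\rho$, however large it is. A class in $H^1_f(E,\rho\otimes\chi)$ gives a vector in the kernel of a tame height pairing on a mod $\ell$ Selmer group. We write this pairing as a function of a Frobenius element at $p$. Multiplying that element by commutators adds an arbitrary alternating form, so the pairing is usually non-degenerate if the Selmer group has even dimension. Tame heights go back to Mazur--Tate \cite{MT}, and their relation to twisted Selmer groups to Bertolini--Darmon \cite{BD}. Lowering Selmer ranks by twisting is the method of Mazur--Rubin \cite{MR07,MR18}, in which the conductor acquires a new prime at each step. That would be of no use for $\cL_p$, which sees only characters ramified at $p$.

In Sections \ref{fam} and \ref{zeros} we pass from Selmer groups to $L$-values, and prove the required parity statement. A central zero makes a theta lift to a unitary group in $N+2$ variables cuspidal, and deforming this lift in a Coleman family produces a Selmer class. Results of this kind are due to Bella\"iche--Chenevier \cite{BC} and Skinner--Urban \cite{SU}, and our argument follows that of Hernandez \cite{Her} for $N=1$. We give a full proof because we need a version with no restriction on the weight or the ramification. A sieve over $\ell$ then gives Theorem \ref{thm1}.

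In Section \ref{plf} we deduce our second main result.

\begin{mainthm}\label{thm2}
Let $\pi\times\sigma$ be as above, and assume one of the following.
\begin{enumerate}
\item[(i)] We have $n=2$ and $\lambda_1-\lambda_2\notin\{\mu_1-\mu_2,\mu_2-\mu_3\}$, and the representation $\Pi_1=\pi_E\boxtimes\sigma_E$ of $\GL_6(\A_E)$ is cuspidal and not self-dual.
\item[(ii)] The integer $n$ is arbitrary, and $\pi_E\boxtimes\sigma_E$ is an isobaric sum of representations $\Pi_1,\dots,\Pi_r$ as in Theorem \ref{thm1}.
\end{enumerate}
Then the following hold for every $p\in\cP$ outside a set of density zero.
\begin{enumerate}
\item[(a)] $\cL_p(\ps)\neq0$ for every non-critical $p$-refinement, and $\cL_p(\Phi_\Omega)\neq0$ for every Coleman family $\Phi_\Omega$ through it as in \cite{Dim}.
\item[(b)] If $\pi\times\sigma$ is ordinary at $p$, there is a character $\chi$ of conductor $p$ such that $L(1/2,\pi\times(\sigma\otimes\chi\psi))\neq0$ for all but finitely many finite order characters $\psi$ of the anticyclotomic $\Z_p$-extension.
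\end{enumerate}
\end{mainthm}

These results fall short of Liu's conjecture in several respects. The conjecture concerns every $p$ and the torsion-free quotient of $\Gac$, whereas we treat almost all $p$ and our characters are non-trivial on the torsion subgroup. Self-dual representations are excluded (Remark \ref{selfdual}). Finally, for general $\pi\times\sigma$ with $n\geq3$, hypothesis (ii) includes a case of functoriality. Remark \ref{examples} gives a class of examples, for every $n$ and every weight, where no functoriality is needed.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

Let $\eta$ be the quadratic character of $E/\Q$, let $h_E$ be the class number, and let $c\in G_\Q$ be a complex conjugation. For $g\in G_E$ put $g^c=cgc$. If $M$ is a $G_E$-module, $M^c$ is the same group with $g$ acting by $g^c$. We give $G_E$ its Haar probability measure. An \emph{anticyclotomic character} is a finite order Hecke character of $E$ trivial on $\A^\times$.

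For each $\ell$ fix an isomorphism $\C\cong\overline\Q_\ell$. We write $\cyc$ for the cyclotomic character, of Hodge--Tate weight $-1$, and $\omega=\omega_\ell$ for its reduction. Class field theory sends uniformisers to geometric Frobenius, but a \emph{Frobenius element} is always an arithmetic one.

We consider cuspidal representations $\Pi$ of $\GL_N(\A_E)$ with $\Pi^c\cong\Pi^\vee$ and archimedean parameter
\begin{equation}\label{exponents}
\bigoplus_{i=1}^N(z/\bar z)^{k_i},\qquad k_1>\dots>k_N,\quad k_i\in\tfrac12+\Z.
\end{equation}
We call the $k_i$ the \emph{exponents}, and write $a$ and $b$ for the numbers of positive and negative ones. The root number is $\varepsilon(\Pi)=\pm1$. Let $\xi$ be a Hecke character of $E$ with $\xi|_{\A^\times}=\eta^N$, chosen unramified at the split prime $\ell$ under consideration.

\begin{definition}
Such a $\Pi$ is definite if $\Pi\otimes\xi$ is the standard base change of an automorphic representation of $U(V)$, for a positive definite Hermitian space $V$.
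\end{definition}

This does not depend on $\xi$, and it is often automatic (Lemma \ref{definite}). We use the endoscopic classification for unitary groups \cite{Mok,KMSW} throughout. The multiplicity formula is needed only for generic parameters.

Let $\chi$ be an anticyclotomic character of odd order, ramified only at split primes. It is trivial at each non-split place, and at a split prime the local root number is the value of a central character at $-1$. Hence
\begin{equation}\label{signtwist}
\varepsilon(\Pi\otimes\chi)=\varepsilon(\Pi).
\end{equation}
Moreover $\Pi\otimes\chi$ is definite if $\Pi$ is.

\subsection{Galois Representations}

There is a semisimple representation $\rho=\rho_{\Pi,\ell}$ of $G_E$ corresponding to $\Pi|\det|^{1/2}$ at every finite place; see \cite[Theorem 2.1.1]{BLGGT} and \cite{Car}. It is pure of weight $-1$. Its Hodge--Tate weights are the $k_i-\frac12$ at one embedding of $E$ and the $-k_i-\frac12$ at the other. It is crystalline if $\Pi$ is unramified at $\ell$. By the sign theorem of \cite{BCsign}, it carries a perfect pairing with
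\begin{equation}\label{pairing}
(x,y)=(y,x),\qquad (gx,g^cy)=\cyc(g)(x,y).
\end{equation}
Equivalently, $\operatorname{Ind}_E^\Q\rho$ is symplectic with multiplier $\cyc$. Purity gives
\begin{equation}\label{purity}
H^i(E_w,\rho)=0\quad(w\nmid\ell,\ i\geq 0),\qquad \Dc(\rho|_{G_{E_v}})^{\varphi=1}=0\quad(v\mid\ell).
\end{equation}
We write $H^1_f$ for the groups of Bloch and Kato \cite{BK}.

We say that $\Pi$ satisfies (Irr) if $\rho_{\Pi,\ell}$ is irreducible for a set of $\ell$ of Dirichlet density one. This holds if $N\leq6$ \cite{Xia}, or if $\Pi$ is square-integrable at a finite place \cite{TY}.

\begin{lemma}\label{setP}
The set $\cP$ has positive density, and contains every split prime at which all the $\Pi_i$ are unramified and ordinary. Suppose that, for some $\ell$, the projective image of each $\rho_{\Pi_i,\ell}$ has connected Zariski closure. Then $\cP$ has density one among the split primes.
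\end{lemma}

\begin{proof}
At an ordinary prime the Satake parameters have $p$-adic valuation in $\frac12+\Z$, so they are not $\pm1$.

Let $\mathbf G$ be the Zariski closure of the image of $\bigoplus\rho_i\oplus\cyc$, where $\rho_i=\rho_{\Pi_i,\ell}$. Put $f_i(g)=\det(\rho_i(g)^2-\cyc(g))$. An unramified split prime $p\neq\ell$ lies in $\cP$ exactly when no $f_i$ vanishes at its Frobenius. By \cite{Ser}, the relative density of $\cP$ is the proportion of components of $\mathbf G$ on which no $f_i$ vanishes identically.

The Hodge--Tate cocharacter $h$ takes values in $\mathbf G^0$. It has even weights on $\rho_i(g)^2$ and an odd weight on $\cyc$. So $f_i(\gamma h(t))$ is not identically zero if $\rho_i(\gamma)$ is scalar. Such a $\gamma$ exists in the identity component, and in every component under the connectedness assumption.
\end{proof}

\subsection{Residual Images}

By a theorem of Nori \cite[Theorem E]{Nor}, if $\ell$ is large in terms of $d$ and $\Gamma\subset\GL_d(\Fl)$ acts semisimply, then $H^1(\Gamma,\Fl^d)=0$.

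\begin{definition}
A prime $\ell>N$ is good for $\Pi$ if:
\begin{itemize}
\item it splits in $E$, is prime to $6h_E$, and is large enough for Nori's theorem with $d=2N+1$;
\item $\Pi$ is unramified at $\ell$;
\item the reduction of $\rho$ has an absolutely irreducible model $T$ over $\Fl$, and $T\not\cong T^c$.
\end{itemize}
An element $g\in G_E$ is admissible for $T$ if $\omega(g)=1$ and $g-1$ is invertible on $T$.
\end{definition}

For the rest of this section let $\Pi_1,\dots,\Pi_r$ be as in Theorem \ref{thm1}, and put $N=\sum N_i$. Let $F\supset E$ be a Galois number field containing the coefficients of all their Frobenius polynomials. Let $\Lambda$ be the set of primes that split completely in $F$ and are good for every $\Pi_i$.

The set $\Lambda$ contains all primes split in $F$ outside a set of Dirichlet density zero. Indeed, residual irreducibility follows from (Irr) and \cite[Proposition 5.3.2]{BLGGT}. Since $\Pi_i\not\cong\Pi_i^c$, comparing one Frobenius polynomial gives $T_i\not\cong T_i^c$ for large $\ell$. For $\ell\in\Lambda$ each $\rho_{\Pi_i,\ell}$ has a model over $\Z_\ell$, by \cite{Cy}.

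\begin{lemma}\label{homothety}
Let $E'/E$ be a finite Galois extension. There is an integer $m\geq1$ with the following property. For all $\ell\in\Lambda$ and $z\in\Fl^\times$, some $h\in G_{E'}$ acts on every $T_i$ as $z^m$ and has $\omega(h)=z^{2m}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the image of $G_E$ on $\bigoplus T_i$. It has no non-trivial normal $\ell$-subgroup. By \cite[Theorem 0.2]{LP} it has normal subgroups $\Gamma_2\subset\Gamma_1$ such that $e=[\Gamma:\Gamma_1]$ is at most a constant $J=J(N)$, the group $\Gamma_2$ is abelian of order prime to $\ell$, and $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $\ell$.

The eigenspaces $Y$ of $\Gamma_2$ in $T_i\otimes\overline{\mathbb F}_\ell$ are permuted transitively by $\Gamma$. Each is stable under $\Gamma_1$, because there are fewer than $\ell$ of them and $\Gamma_1/\Gamma_2$ is generated by elements of $\ell$-power order.

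Choose $g$ with $\omega(g)=z$ and put $\gamma=gg^c$. By \eqref{pairing}, $\det(\gamma|T_i)=z^{N_i}$ and $\omega(\gamma)=z^2$. Let $H\subset G_E$ be the preimage of $\Gamma_1$, and let $h_0\in H$ represent the transfer of $\gamma$ to $H^{\mathrm{ab}}$. As $\Gamma_1/\Gamma_2$ is perfect, we may take $h_0$ with image in $\Gamma_2$, so that it is a scalar on each $Y$.

The transfer is invariant under conjugation by $G_E$, so $\det(h_0|Y)$ is the same for all $Y$ in $T_i\otimes\overline{\mathbb F}_\ell$. Hence $h_0^{N_i}$ acts on $T_i$ as the scalar $\det(h_0|T_i)=z^{N_ie}$. Also $\omega(h_0)=z^{2e}$. Take $m=J!\,N_1\cdots N_r[E':E]$ and $h=h_0^{m/e}$.
\end{proof}

\begin{proposition}\label{admissible}
Let $E'/E$ be finite Galois, and let $U$ be a coset of $G_{E'}$ containing a Frobenius element $\phi$ above some $q\in\cP$. There is a subset $\Lambda_U\subset\Lambda$ with $\sum_{\ell\in\Lambda_U}1/\ell=\infty$ such that, for $\ell\in\Lambda_U$, the elements admissible for every $T_i$ make up a proportion at least $4^{-N}$ of the non-empty set $U\cap\ker\omega_\ell$.
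\end{proposition}

\begin{proof}
The number $D=\prod_i\det(\rho_{\Pi_i,\ell}(\phi)^2-q)\in F$ is independent of $\ell\neq q$, and non-zero because $q\in\cP$. Let $\Lambda_U$ consist of the $\ell\in\Lambda$ which are prime to $qD$ and split completely in $\Q(\mu_{2m},q^{1/2m})$. This set has positive Dirichlet density.

For such $\ell$, apply Lemma \ref{homothety} with $z^{2m}=q$ and put $g_0=\phi h^{-1}$. Then $g_0\in U\cap\ker\omega$, and $g_0^2$ acts on $T_i$ as $\phi^2/q$. So $g_0$ is admissible for every $T_i$.

The function $f(x)=\prod_i\det(g_0x-1|T_i)$ on the group $G_{E'}\cap\ker\omega$ is therefore non-zero. It is a sum of matrix coefficients of the exterior algebra of $\bigoplus T_i$, so its translates span a space of dimension at most $4^N$. Choose a basis consisting of translates. At each point some translate is non-zero, hence so is some member of the basis. Thus $4^N$ translates of the support of $f$ cover the group.
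\end{proof}

\section{Tame Heights}\label{heights}

In this section $\ell$ is good for $\Pi$, and we assume that $T$ has an admissible element. In particular $T$ and $T^c$ are non-trivial.

Let $\bT$ be a stable lattice in $\rho$ over the ring of integers $\cO$ of a finite extension of $\Q_\ell$, with uniformiser $\varpi$ and residue field $k$. Put $\oT=\bT/\varpi=T\otimes k$. We scale \eqref{pairing} so that it reduces to a perfect pairing on $T$. Let $\Sigma$ be a finite $c$-stable set of finite places containing those above $\ell$ and those where $\Pi$ or $E/\Q$ ramifies. Let $G_\Sigma$ be the Galois group of the maximal extension of $E$ unramified outside $\Sigma$.

\subsection{Local Conditions}

For a lattice, $H^1_f$ denotes the preimage of the rational $H^1_f$. For $w\in\Sigma$ let $\cF_w$ be the image of $H^1_f(E_w,\bT)$ in $H^1(E_w,\oT)$. Put
$$S(\Pi)=\{s\in H^1(G_\Sigma,\oT): s_w\in\cF_w\text{ for all }w\in\Sigma\}.$$
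This group is unchanged if $\Sigma$ is enlarged. For a cocycle $s$, let $s^c$ be the $\oT^c$-valued cocycle $g\mapsto s(g^c)$. By \cite[Proposition 3.8]{BK}, the conditions $\cF_w$ are \emph{self-dual}: $\cF_w$ and $\cF_{\bar w}$ are exact annihilators under $\inv_w(s\cup s'^c)$.

Since $H^0(E_w,\rho)=0$, the $\varpi$-torsion of $H^1(E_w,\bT)$ is $H^0(E_w,\oT)$. Hence
\begin{equation}\label{localdim}
\dim\cF_w=\dim H^0(E_w,\oT)+\dim H^1_f(E_w,\rho).
\end{equation}
The last term is $0$ if $w\nmid\ell$, and is the number of negative Hodge--Tate weights if $w\mid\ell$.

The next lemma is a case of \cite[Theorem 1.4]{MR07}.

\begin{lemma}\label{lagrangian}
Let $\cF$ and $\cF'$ be self-dual local conditions on $\oT$ which agree at non-split places, with Selmer groups $S$ and $S'$. Then
$$\dim S-\dim S'\equiv\sum_{\{w,\bar w\}\ \mathrm{split}}(\dim\cF_w-\dim\cF'_w)\pmod 2.$$
\end{lemma}

\begin{proof}
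The form $\sum_w\inv_w(s\cup s'^c)$ on $\bigoplus_{w\in\Sigma}H^1(E_w,\oT)$ is symmetric, because $\operatorname{Ind}\oT$ is symplectic. The subspaces $\cF$ and $\cF'$ are Lagrangian. So is the image $I$ of $H^1(G_\Sigma,\oT)$, by Poitou--Tate duality. For three Lagrangians in a quadratic space,
$$\dim(I\cap\cF)-\dim(I\cap\cF')\equiv\dim\cF/(\cF\cap\cF')\pmod2.$$
The left side is $\dim S-\dim S'$. A split pair contributes $\dim\cF_w+\dim\cF'_w-2\dim(\cF_w\cap\cF'_w)$ to the right side.
\end{proof}

Fix a root of unity $\zeta$ of order $\ell^m$. Let $\chi=\zeta^{\tilde\alpha}$ be an anticyclotomic character of order $\ell^m$ whose conductor is a split prime $p$ not below $\Sigma$, and put $\alpha=\tilde\alpha\bmod\ell$. Let $\bT_\chi$ be the twist of $\bT$ over the ring of integers $\cO'$ of $\cO[1/\ell](\zeta)$. Put $R=k[u]/(u^2)$ and $\oT_\alpha=\oT\otimes_kR(1+u\alpha)$. We work in one of two situations.

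\begin{enumerate}
\item[(A)] $\cO=\Z_\ell$ and $m=1$. Then $u=\zeta-1$ is a uniformiser of $\cO'$, and $\bT_\chi/u^2=\oT_\alpha$. Let $\cG_w$ and $\cF_w(\chi)$ be the images of $H^1_f(E_w,\bT_\chi)$ in $H^1(E_w,\oT_\alpha)$ and $H^1(E_w,\oT)$.
\item[(B)] $(\zeta-1)^2$ divides $\varpi$, and $\chi_w=1$ for all $w\in\Sigma$. Let $\cG_w=\cF_w\otimes_kR$ and $\cF_w(\chi)=\cF_w$.
\end{enumerate}

In both cases the conditions $\cF_w(\chi)$ are self-dual. Their Selmer group $S(\chi)$ depends only on $\chi_\Sigma=(\chi_w)_{w\in\Sigma}$. By \eqref{localdim} and Lemma \ref{lagrangian},
\begin{equation}\label{sameparity}
\dim S(\chi)\equiv\dim S(\Pi)\pmod2.
\end{equation}

\begin{lemma}\label{firstorder}
In both cases the following hold.
\begin{enumerate}
\item[(1)] $\cG_w$ maps onto $\cF_w(\chi)$. If $x\in H^1(E_w,\oT)$ and $ux\in\cG_w$, then $x\in\cF_w(\chi)$.
\item[(2)] If $H^1_f(E,\rho\otimes\chi)\neq0$, there is a class $y\in H^1(G_{\Sigma\cup\{p\}},\oT_\alpha)$ which lies in $\cG_w$ for all $w\in\Sigma$ and is non-zero modulo $u$.
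\end{enumerate}
\end{lemma}

\begin{proof}
In (1), only the second assertion in case (A) needs proof. Lift $ux$ to $x_1\in H^1_f(E_w,\bT_\chi)$. It vanishes modulo $u$, so $x_1=ux_2$, and $x_2\in H^1_f$ because this submodule is saturated. The difference between $x$ and the reduction of $x_2$ is killed by $u\colon H^1(E_w,\oT)\to H^1(E_w,\oT_\alpha)$, so it comes from $H^0(E_w,\oT)$. It is therefore the reduction of a torsion class, and torsion classes lie in $H^1_f$.

For (2), take a class in $H^1_f(E,\bT_\chi)$ which is not divisible by a uniformiser, and reduce it modulo $(\zeta-1)^2$. In case (A) this is $y$. In case (B) the ring $\cO'/(\zeta-1)^2$ is a free $R$-module, with $u$ acting as $\zeta-1$. We take for $y$ a coordinate which is non-zero modulo $u$.
\end{proof}

\subsection{The Height Pairing}

Let $E_m$ be the field generated over $E(\mu_{\ell^m})$ by the $\ell^m$-th roots of the $\Sigma$-units. In case (A), let $\cA$ be the set of all admissible elements. In case (B), let $\cA$ be the set of admissible elements fixing $E_m$. The latter set is non-empty, since it contains a high $\ell$-power of any admissible element.

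Let $p$ be a split prime not below $\Sigma$. Let $\fP$ be a place of $\overline\Q$ above it, with Frobenius element $g\in\cA$, and put $\fp=\fP\cap E$. Then $p\equiv1\bmod\ell^m$. As $\ell\nmid6h_E$, there is a unique anticyclotomic character $\chi_\fP$ of conductor $p$ and order $\ell^m$ whose restriction to $\cO_{E_\fp}^\times$ is the $\ell^m$-th power residue symbol modulo $\fP$.

Suppose $w\in\Sigma$ and $w^{h_E}=(x)$. Then the value of $\chi_\fP^{h_E}$ at a uniformiser of $w$ is the inverse of the symbol of $x/\bar x$. Hence $(\chi_\fP)_\Sigma$ depends only on $g|_{E_m}$, and it is trivial in case (B). We may therefore write $S_g$ for $S(\chi_\fP)$. By Chebotarev's theorem this defines $S_g$ for every $g\in\cA$.

Identify $\mu_\ell$ with $\Fl$ using $\zeta^{\ell^{m-1}}$. By local class field theory, there is a sign $\kappa$ depending only on conventions such that
\begin{equation}\label{localcft}
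\inv_\fp(\alpha\cup\beta)=\kappa\,\beta(g),\qquad\inv_{\bar\fp}(\alpha\cup\beta')=\kappa\,\beta'(g^c)
\end{equation}
for unramified classes $\beta\in H^1(E_\fp,k(1))$ and $\beta'\in H^1(E_{\bar\fp},k(1))$. The second formula follows from the first by applying $c$, which acts by $-1$ on both $\alpha$ and $\mu_\ell$.

For each of the finitely many groups $S_g$, choose representing cocycles linearly. For $s,s'\in S_g$, the class of $s\cup s'^c$ in $H^2(G_\Sigma,k(1))$ is locally trivial, by self-duality. It is therefore trivial, since $\ell\nmid h_E$. Choose a cochain $\theta=\theta_{s,s'}$, bilinearly in $(s,s')$, with $d\theta=s\cup s'^c$. Explicitly,
\begin{equation}\label{theta}
\theta(g_1g_2)=\theta(g_1)+\omega(g_1)\theta(g_2)-\big(s(g_1),g_1^c\,s'(g_2^c)\big).
\end{equation}
If $g$ is admissible then so is $g^c$, by \eqref{pairing}. For $h\in\{g,g^c\}$ define a bilinear form on $S_g$ by
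$$\Psi_h(s,s')=\big((h-1)^{-1}s(h),\,s'(h^c)\big)-\theta_{s,s'}(h).$$

\begin{proposition}\label{height}
There is a bilinear form $C$ on $S_g$, depending only on $g|_{E_m}$, with the following property. If $g\in\cA$ is a Frobenius element at $\fP$ as above, and
$$H_g=\Psi_g+\Psi_{g^c}+C$$
is non-degenerate, then $H^1_f(E,\rho\otimes\chi_\fP)=0$.
\end{proposition}

\begin{proof}
A cochain $y=s+uy_1$ with values in $\oT_\alpha$ is a cocycle exactly when $ds=0$ and $dy_1=-\alpha\cup s$. In that case
$$e(y,s')=y_1\cup s'^c-\alpha\cup\theta_{s,s'}$$
is a $2$-cocycle with values in $k(1)$. The same holds on a decomposition group.

Let $w\in\Sigma$ and $s,s'\in S_g$. By Lemma \ref{firstorder}(1), the restriction of $s$ lifts to a local cocycle $y_w$ with class in $\cG_w$. Two such lifts differ by $ux$ with $x\in\cF_w(\chi)$, and $\inv_w(x\cup s'^c)=0$. So
$$C(s,s')=\kappa\sum_{w\in\Sigma}\inv_we(y_w,s')$$
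is well defined and bilinear, and depends only on $\chi_\Sigma$.

Suppose now that $H^1_f(E,\rho\otimes\chi_\fP)\neq0$, and take $y$ as in Lemma \ref{firstorder}(2). Since $g$ and $g^c$ are admissible, $\oT$ has no cohomology at $\fp$ or $\bar\fp$, and so neither has $\oT_\alpha$. The reduction of $y$ is therefore a non-zero element $s$ of $S_g$. After changing $y$ by a coboundary, we have $y=s+uy_1$ with $s$ the chosen cocycle.

At $\fp$, the cocycle $y$ is the coboundary of some $t+ut_1$. This means that $s=dt$ and $y_1=\alpha\cup t+dt_1$, and in particular $t=(g-1)^{-1}s(g)$. Thus $e(y,s')$ is locally cohomologous to $\alpha\cup\beta$, where $\beta=t\cup s'^c-\theta$ is an unramified cocycle with $\beta(g)=\Psi_g(s,s')$. By \eqref{localcft} its invariant at $\fp$ is $\kappa\Psi_g(s,s')$. In the same way its invariant at $\bar\fp$ is $\kappa\Psi_{g^c}(s,s')$.

Outside $\Sigma\cup\{p\}$ the cocycle $e(y,s')$ is unramified. Its invariants sum to zero, so $H_g(s,s')=0$ for all $s'\in S_g$. Hence $H_g$ is degenerate.
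\end{proof}

The map $g\mapsto(S_g,H_g)$ is locally constant on $\cA$. We now determine how it changes under commutators. Let $L$ be the field cut out by $T\oplus T^c\oplus\mu_\ell$, which is Galois over $\Q$. Let $E'/E$ be finite Galois of degree prime to $\ell$. Let $Z$ be the group generated by the commutators of $G_{LE'(\mu_{\ell^m})}$. It fixes $L$, $E'$ and $E_m$, so $Z\cA=\cA$ and $S_{zg}=S_g$ for $z\in Z$.

\begin{proposition}\label{commutator}
For $g\in\cA$ there is a homomorphism $A$ from $Z$ to the alternating forms on $S_g$ such that $H_{zg}=H_g+A(z)$. Its image contains the restriction of $f\wedge f'$ for all $f,f'\in\Hom(H^1(G_\Sigma,T),\Fl)$.
\end{proposition}

\begin{proof}
Cocycles restrict to homomorphisms on $G_L$, so $s(z)=s(z^c)=0$ for $z\in Z$. By \eqref{theta}, $H_{zg}-H_g$ is the form $A(z)=-\theta(z)-\theta(z^c)$, which is additive in $z$.

Let $z=\gamma\delta\gamma^{-1}\delta^{-1}$. Comparing $\theta(\gamma\delta)$ with $\theta(\delta\gamma)$, and doing the same for $z^c$, gives
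\begin{equation}\label{formA}
\begin{split}
A(z)(s,s')={}&\big(s(\gamma),s'(\delta^c)\big)-\big(s(\delta),s'(\gamma^c)\big)\\
&+\big(s(\gamma^c),s'(\delta)\big)-\big(s(\delta^c),s'(\gamma)\big).
\end{split}
\end{equation}
This is alternating in $(s,s')$ because the pairing \eqref{pairing} is symmetric.

Put $Q=H^1(G_\Sigma,T)$, and consider the $G_E$-equivariant homomorphism
$$\mathrm{ev}\colon G_L\to\Hom(Q,T)\oplus\Hom(Q,T^c),\qquad\gamma\mapsto\big(s\mapsto s(\gamma),\ s\mapsto s(\gamma^c)\big).$$
By Nori's theorem $H^1(L/E,T)=0$, so no non-zero class in $Q$ vanishes on $G_L$. As $T$ and $T^c$ are absolutely irreducible, $\mathrm{ev}$ is onto each summand. As they are not isomorphic, $\mathrm{ev}$ is onto.

It remains onto on $G_{LE'(\mu_{\ell^m})}$. Indeed, $E'$ has degree prime to $\ell$, and $G_E$ acts trivially on $\Gal(L(\mu_{\ell^m})/L)$, while the target has no trivial quotient.

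Choose $t,t'\in T$ with $(t,t')=1$, and then $\gamma,\delta$ with $\mathrm{ev}(\gamma)=(f\cdot t,0)$ and $\mathrm{ev}(\delta)=(0,f'\cdot t')$. Then \eqref{formA} equals $f(s)f'(s')-f'(s)f(s')$.
\end{proof}

\begin{remark}\label{selfdual}
If $T\cong T^c$, the two components of $\mathrm{ev}$ are not independent, and Proposition \ref{commutator} fails. For the base change of an elliptic curve this is the familiar degeneracy of the anticyclotomic height on each eigenspace of complex conjugation \cite{BD}.
\end{remark}

\subsection{The Twisting Theorem}

\begin{lemma}\label{random}
Let $H$ be a bilinear form on an $\Fl$-vector space of even dimension $d$. The proportion of alternating forms $A$ for which $H+A$ is degenerate is at most $2/(\ell-1)$.
\end{lemma}

\begin{proof}
For $v\neq0$, the functional $A(v,\cdot)$ is equidistributed among those vanishing at $v$. So $v$ lies in the left kernel of $H+A$ with probability $\ell^{1-d}$ if $H(v,v)=0$, and with probability $0$ otherwise.

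If $H$ is not alternating, at most $2\ell^{d-1}/(\ell-1)$ lines satisfy $H(v,v)=0$, and the bound follows. If $H$ is alternating, the expected number of lines in the kernel is less than $\ell/(\ell-1)$. A non-zero kernel then has even dimension, so it contains at least $\ell+1$ lines, and the bound follows again.
\end{proof}

\begin{theorem}\label{twisting}
Assume that $\dim S(\Pi)$ is even.
\begin{enumerate}
\item[(1)] There is an anticyclotomic character $\chi$ of $\ell$-power order, whose conductor is a split prime $p\neq\ell$, with $H^1_f(E,\rho\otimes\chi)=0$.
\item[(2)] If $\cO=\Z_\ell$, there is an open and closed set $\mathcal B\subset G_E$ of admissible elements with the following properties.
\begin{itemize}
\item If a split prime $p$ not below $\Sigma$ has a Frobenius element in $\mathcal B$, then $H^1_f(E,\rho\otimes\chi)=0$ for every anticyclotomic $\chi$ of conductor $p$ and order $\ell$.
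\item Let $E'/E$ be finite Galois of degree prime to $\ell$, and $U$ a coset of $G_{E'}$. The admissible elements of $U$ outside $\mathcal B$ have measure at most $\frac{2}{\ell-1}\vol(U\cap\ker\omega)$.
\end{itemize}
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), work in case (B) with $m$ large and $E'=E$, and take $g\in\cA$. Choose functionals $f_1,\dots,f_{2j}$ as in Proposition \ref{commutator} which restrict to a basis of the dual of $S_g=S(\Pi)$. The polynomial
$$\det\Big(H_g+\sum_{i=1}^jx_i\,f_{2i-1}\wedge f_{2i}\Big)\in k[x_1,\dots,x_j]$$
has degree at most $2$ in each variable, and the coefficient of $\prod x_i^2$ is $1$. It is therefore non-zero at some point of $\Fl^j$. So $H_{zg}$ is non-degenerate for some $z\in Z$. Chebotarev's theorem and Proposition \ref{height} now give $\chi$.

For (2), work in case (A), and let $\mathcal B$ be the set of $g$ with $H_g$ non-degenerate. The characters of conductor $p$ and order $\ell$ are the conjugates of $\chi_\fP$ over $\Q_\ell$, and $\rho$ is defined over $\Q_\ell$. So Proposition \ref{height} gives the first property.

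The admissible elements of $U$ form a union of cosets $Zg$. By Proposition \ref{commutator}, the form $H_{zg}-H_g$ is equidistributed among all alternating forms on $S_g$ as $z$ runs over the image of $Z$ in a large finite quotient. The second property follows from \eqref{sameparity} and Lemma \ref{random}.
\end{proof}

\section{Coleman Families}\label{fam}

Let $\ell$ be an odd split prime. Let $W$ be a Hermitian or skew-Hermitian space of dimension $M\equiv N\bmod2$, which is definite or has $M\geq3$. Let $\Theta$ be a cuspidal representation of $U(W)$, unramified at $\ell$ and generated by holomorphic forms. The last condition is empty if $W$ is definite.

Take a level $K=K^\ell\cdot\mathrm{Iw}$ which is Iwahori at $\ell$. Let $\He$ be a commutative algebra generated by the spherical Hecke operators, the $U_\ell$-operators normalised by the highest weight, and some Hecke operators at the remaining primes. Fix an eigenvector for $\He$ in $\Theta^K$, and integers $\delta_1>\dots>\delta_M$.

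\begin{theorem}[\cite{Che,AIP,Bra}]\label{families}
There are a smooth connected affinoid curve $X$, a point $x\in X$, a non-constant function $t$ on $X$ vanishing at $x$, and a homomorphism $\He\to\cO(X)$, with the following properties.
\begin{enumerate}
\item[(1)] Evaluation at $x$ gives the chosen eigenvalues.
\item[(2)] Let $z\in X$ be such that $t(z)$ is a sufficiently large positive integer divisible by $\ell-1$. Then evaluation at $z$ gives the eigenvalues of a vector in $\Theta_z^K$, for a holomorphic cuspidal representation $\Theta_z$. Its infinitesimal character is that of $\Theta$, in a fixed ordering, plus $t(z)\delta$.
\end{enumerate}
\end{theorem}

This is the restriction of the eigenvariety to a line in weight space. Over a small disc in that line, the overconvergent cusp forms of bounded slope form a finite projective module, and $X$ is the normalisation of a component of its Hecke algebra. Part (2) is the classicality of forms of small slope. The definite case is due to Chenevier. The other case is Brasca's extension of the work of Andreatta--Iovita--Pilloni, applied after extending $\Theta$ to the similitude group. The weight of $\Theta$ need not be cohomological, but cuspidality is essential.

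We call the points in (2) \emph{classical}. As $t$ is an open map, every neighbourhood of $x$ contains classical points with $t(z)$ arbitrarily large. We may therefore shrink $X$ around $x$, or replace it by a finite cover.

At a classical point the weight is very regular, so the Arthur parameter of $\Theta_z$ is generic. Thus $\Theta_z$ is tempered everywhere. Its base change, twisted by $\xi^{-1}|\cdot|^{1/2}$, corresponds at every finite place to a semisimple representation $\rho_z$, pure of weight $-1$. The traces of the $\rho_z$ interpolate to a continuous pseudocharacter $G_E\to\cO(X)$ \cite[\S7]{Che}.

In the next two lemmas, $\cM$ is a free $\cO(X)$-module with a continuous action of $G_E$, such that $\cM_z\cong\rho_z$ for all but finitely many classical $z$.

For $v\mid\ell$, identify $U(W)(\Q_\ell)$ with $\GL_M(E_v)$. The $U_\ell$-eigenvalues define a \emph{refinement}, that is, a character $(\nu_1\xi_v,\dots,\nu_M\xi_v)$ in the normalised Jacquet module of $\Theta_\ell$.

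\begin{lemma}\label{atl}
The number $\ell^{-1/2}\nu_1(\ell)$ is an eigenvalue of $\varphi$ on $\Dc(\cM_x|_{G_{E_v}})$. Moreover $\Theta_z$ is unramified at $\ell$ when $t(z)$ is large.
\end{lemma}

\begin{proof}
The Hodge--Tate weights $h_1(z)<\dots<h_M(z)$ of $\rho_z$ at $v$ are affine functions of $t(z)$ with integer coefficients, so they extend to $X$. By the normalisation of the $U_\ell$-operators, there are $F_i\in\cO(X)^\times$ with
$$\ell^{h_i(z)}F_i(z)=\ell^{-1/2}\nu_{i,z}(\ell)$$
at $x$ and at all classical points. For large $t(z)$ these numbers have widely separated valuations. So $\Theta_{z,\ell}$ is an irreducible unramified principal series, and they are the crystalline eigenvalues of $\rho_z$.

Near $x$, twist $\cM$ by a family of powers of $\cyc$ so that $h_1$ becomes $0$. At the classical points there is then a crystalline period with eigenvalue $F_1(z)$, and the other Hodge--Tate weights tend to infinity with $t(z)$. Kisin's theorem \cite[Corollary 5.15]{Kis} (see also \cite[\S3.3]{BC}) says that in this situation every fibre has a crystalline period with eigenvalue the value of $F_1$. Untwisting at $x$ gives the claim.
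\end{proof}

There is an analogue at a prime $q\neq\ell$ where $W_q$ is isotropic. Let $P$ be the stabiliser of an isotropic line, with Levi factor $E_q^\times\times U(W'_q)$, where $E_q=E\otimes\Q_q$. Suppose that the character $\nu\xi$ of $E_q^\times$ occurs in the normalised Jacquet module of $\Theta_q$ along $P$.

Take $K_q$ small, with an Iwahori decomposition for $P$, and include in $\He$ the operators $[K_qyK_q]$ for contracting $y\in E_q^\times$. By \cite[\S4]{Cas}, their systems of non-zero eigenvalues correspond to the characters of $E_q^\times$ on the invariants of the Jacquet module. Choose the eigenvector corresponding to $\nu\xi$.

\begin{lemma}\label{atq}
For each $w\mid q$, the Weil group of $E_w$ acts on some line in $\cM_x$ by $\nu_w|\cdot|^{1/2}$.
\end{lemma}

\begin{proof}
After shrinking $X$, the eigenvalues define a smooth character $\boldsymbol\nu\colon E_q^\times\to\cO(X)^\times$ specialising to $\nu$. For classical $z$, the character $\boldsymbol\nu_z\xi$ occurs in the Jacquet module of the tempered representation $\Theta_{z,q}$.

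We use the description of such exponents by Jordan blocks (\cite{MoT,Moe}, and the theory of segments if $q$ splits). It says that $\boldsymbol\nu_{z,w}=\nu_0|\cdot|^{(d-1)/2}$, where $\nu_0$ is unitary and the $L$-parameter of $\Theta_{z,q}$ at $w$ contains $\nu_0\xi_w\boxtimes S_d$. Here $S_d$ is the $d$-dimensional irreducible representation of $\mathrm{SL}_2$.

By local-global compatibility, $\boldsymbol\nu_{z,w}|\cdot|^{1/2}$ occurs in the kernel of the monodromy operator of $\rho_z$. So the Weil group acts by this character on a line in $\cM_z$. The existence of such a line is a Zariski closed condition on $z$. It holds at infinitely many points, and therefore at $x$.
\end{proof}

\section{Central Zeros and Selmer Groups}\label{zeros}

\subsection{Theta Lifts}

Let $\Pi$ be definite, and let $\tau$ be an automorphic representation of $U(V)$ with base change $\Pi\otimes\xi$. We consider its theta lifts to skew-Hermitian spaces of dimension congruent to $N$ modulo $2$, with both splitting characters equal to $\xi$. We use the following facts.

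\begin{enumerate}
\item[(T1)] For each place $v$ there is a unique space $W_v^0$ of dimension $N$ to which $\tau_v$ has non-zero lift $\tau_v^0$. This lift has the same $L$-parameter as $\tau_v$. The $W_v^0$ come from a global space if and only if $\varepsilon(\Pi)=+1$. The same holds with the roles of Hermitian and skew-Hermitian spaces exchanged \cite{HKS,GI}.
\item[(T2)] For finite $v$, let $\mathbb H$ be the hyperbolic plane. The lift of $\tau_v$ to $W_v^0\oplus\mathbb H$ is the Langlands quotient of $\xi|\cdot|^{1/2}\rtimes\tau_v^0$. In particular it embeds in $\xi|\cdot|^{-1/2}\rtimes\tau_v^0$ \cite{AG,Min}.
\item[(T3)] The non-zero lifts of $\tau_\infty$ are lowest weight modules. With a suitable sign convention, the lift to signature $(r,s)$ is non-zero if and only if the sequence
$$k_i-\tfrac12(N+1-2i)-\tfrac12(r-s)\qquad(1\leq i\leq N)$$
has at most $r$ positive and at most $s$ negative terms \cite{KV}.
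\item[(T4)] Global lifts to spaces of dimension less than $N$ vanish, since $L(s,\Pi)$ is entire. Let $W$ have dimension $N$ or $N+2$, and suppose that the lifts to the smaller spaces in its Witt tower vanish. Then the lift to $W$ is cuspidal. It is non-zero if and only if all local lifts are non-zero and $L(\frac12(\dim W-N+1),\Pi)\neq0$.
\end{enumerate}

Statement (T4) is the tower property together with the Rallis inner product formula; see \cite{Yam} and \cite[\S11]{GQT}, and \cite{Li} for the convergent range. The difficulty at real places discussed in \cite{GQT} does not arise. Since $U(V)(\mathbb R)$ is compact, the archimedean zeta integral is a projection onto the $\tau_\infty$-isotypic part of the Weil representation.

By (T3), the lifts of $\tau_\infty$ to signatures $(a,b)$ and $(a+1,b+1)$ are non-zero, and the lift to $(a+1,b-1)$ is zero. The lift to $(a+2,b)$ is non-zero if $\pm\frac12$ are not exponents.

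\begin{lemma}\label{definite}
Let $\Pi$ be a conjugate self-dual cuspidal representation satisfying \eqref{exponents}. It is definite if $N\not\equiv2\bmod4$, or if $a=b$ and $\varepsilon(\Pi)=+1$.
\end{lemma}

\begin{proof}
As $\Pi$ is cuspidal, the multiplicity formula imposes no condition. It suffices to find a definite $V$ for which all the local packets are non-empty. If $N\not\equiv2\bmod4$, take $U(V)$ quasi-split at all finite places.

In the second case, take local representations with the given parameters on the split skew-Hermitian space of dimension $2a$. At infinity choose the lift from the compact group provided by (T3). By (T1) their non-zero lifts of equal rank live on the localisations of a global Hermitian space, which is definite.
\end{proof}

\subsection{The Converse Theorem}

\begin{theorem}\label{converse}
Let $\Pi$ be definite, and let $\ell$ be an odd split prime at which it is unramified. Suppose that either
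\begin{enumerate}
\item[(i)] $\varepsilon(\Pi)=+1$ and $L(1/2,\Pi)=0$, or
\item[(ii)] $\varepsilon(\Pi)=-1$ and $\pm\frac12$ are not exponents of $\Pi$.
\end{enumerate}
Then $H^1_f(E,\rho)\neq0$.
\end{theorem}

\begin{proof}
By (T1) there is a global space $W$ of dimension $N+2$ with $W_v=W_v^0\oplus\mathbb H$ for all finite $v$. Its signature is $(a+1,b+1)$ in case (i) and $(a+2,b)$ in case (ii).

The lift of $\tau$ to the previous space in the Witt tower, if there is one, vanishes. In case (i) this is because $L(1/2,\Pi)=0$, and in case (ii) it is because the archimedean lift vanishes. Since $L(3/2,\Pi)\neq0$, the lift $\Theta$ to $W$ is non-zero and cuspidal. It is holomorphic by (T3), and unramified at $\ell$.

By (T2), the character $\xi|\cdot|^{-1/2}$ occurs in the Jacquet module of $\Theta$ at every finite place. At $\ell$ we choose a refinement with $\nu_1=|\cdot|^{-1/2}$ and $\nu_M=|\cdot|^{1/2}$. Passing to the other place above $\ell$ reverses and inverts the refinement, so $\nu_1=|\cdot|^{-1/2}$ at both places. At each prime $q\neq\ell$ where the level is not hyperspecial we choose $\nu=|\cdot|^{-1/2}$. Apply Theorem \ref{families}. By (T2), the pseudocharacter at $x$ is that of $1\oplus\cyc\oplus\rho$.

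\emph{A lattice.} After a finite cover, the pseudocharacter is the trace of a direct sum of absolutely irreducible representations over the function field of $X$. The trivial character has multiplicity one at $x$, so it occurs in the reduction of exactly one summand $\rho_1$.

The rigid local ring $\cO_{X,x}$ is a henselian discrete valuation ring. The image $\mathcal R$ of $\cO_{X,x}[G_E]$ under $\rho_1$ is a finite algebra over it. So the idempotent of $\mathcal R/\operatorname{rad}\mathcal R$ attached to the trivial character lifts to an idempotent $e$ of rank one. Then $\cM_1=\mathcal Re$ is a lattice in $\rho_1$, and the trivial character is the unique simple quotient of its reduction.

Add stable lattices in the other summands and shrink $X$. We obtain a module $\cM=\cM_1\oplus\cM'$. Its fibres are semisimple outside a finite set, so Lemmas \ref{atl} and \ref{atq} apply. They give
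\begin{equation}\label{periods}
\Dc(\cM_x|_{G_{E_v}})^{\varphi=1}\neq0\quad(v\mid\ell),\qquad H^0(E_w,\cM_x)\neq0\quad(w\nmid\ell\text{ dividing the level}).
\end{equation}
At all other places $\cM_x$ is unramified.

\emph{An extension.} Suppose that $\cM_1$ has rank one. At a classical point it is then an algebraic character of weight $-1$, so its two Hodge--Tate weights add up to $-1$. Sen weights are analytic, so the same holds at $x$. This is absurd, since $\cM_{1,x}$ is trivial.

Hence $\cM_{1,x}$ has length at least two, and it has a quotient which is a non-split extension
$$0\to Y\to\mathcal E\to1\to0.$$
Here $Y$ is either $\cyc$ or an irreducible summand of $\rho$.

The functors in \eqref{periods} are left exact. They vanish on $\cyc$ and, by \eqref{purity}, on $\rho$. So they vanish on the kernel of $\cM_x\to1$, and the non-zero vectors in \eqref{periods} have non-zero image in the trivial quotient of $\mathcal E$. Thus $\mathcal E$ is crystalline above $\ell$ and splits at the other places dividing the level. It defines a non-zero class in $H^1_f(E,Y)$.

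Finally $H^1_f(E,\Q_\ell(1))=\cO_E^\times\otimes\Q_\ell=0$. So $Y$ is a summand of $\rho$.
\end{proof}

\subsection{Parity}

\begin{proposition}\label{parity}
Let $\Pi$ be definite with $\varepsilon(\Pi)=+1$. Let $\ell$ be good for $\Pi$, and assume that $T$ has an admissible element. Then $\dim S(\Pi)$ is even.
\end{proposition}

\begin{proof}
Choose non-zero integers $\delta_1>\dots>\delta_N$ of which exactly $a'$ are positive, where $a'\not\equiv a\bmod2$. Apply Theorem \ref{families} to $\tau$, and enlarge $\Sigma$ to contain the places dividing the level.

Let $z$ be a classical point close to $x$, with $t(z)$ large. Then $\rho'=\rho_z$ has the same reduction as $\rho$. It is therefore irreducible, and comes from a definite cuspidal representation $\Pi'$ for which $\ell$ is good. The exponents of $\Pi'$ are $k_i'=k_i+t(z)\delta_i$. Exactly $a'$ of them are positive, and none is $\pm\frac12$. We work over a common coefficient ring $\cO$.

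Choose $j$ such that $\ell^j$ kills the finite groups $H^0(E_w,\rho/\bT)$ for all $w\in\Sigma$ with $w\nmid\ell$. For $z$ close enough to $x$, the traces of $\rho$ and $\rho'$ agree modulo $\ell^{j+1}$. Then $\bT/\ell^{j+1}\cong\bT'/\ell^{j+1}$ by \cite{Cy}, and this identifies $H^0(E_w,\rho/\bT)$ with $H^0(E_w,\rho'/\bT')$. By \eqref{purity}, $\cF_w$ is the image of this group under the connecting map for multiplication by $\varpi$. Hence $\cF_w=\cF'_w$ for $w\nmid\ell$. By \eqref{localdim} and Lemma \ref{lagrangian},
$$\dim S(\Pi')-\dim S(\Pi)\equiv a'-a\equiv1\pmod2.$$

We next compare the local root numbers of the symplectic representations $\operatorname{Ind}\rho$ and $\operatorname{Ind}\rho'$. At a prime $q\neq\ell$, the main theorem of \cite{Nek} says that their ratio is $(-1)^d$ with $d=\sum_{w\mid q}\dim\cF_w/(\cF_w\cap\cF'_w)$. Here $d=0$. At $\ell$ both root numbers are $1$. At infinity the root number of $\operatorname{Ind}\rho$ is
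$$\prod_i(-1)^{|k_i|+1/2}=(-1)^{b}\prod_i(-1)^{k_i+1/2}.$$
Since $t(z)$ is even, it follows that $\varepsilon(\Pi')=(-1)^{a'-a}\varepsilon(\Pi)=-1$.

Suppose that $\dim S(\Pi)$ is odd. Then $\dim S(\Pi')$ is even, and Theorem \ref{twisting}(1) gives $\chi$ with $H^1_f(E,\rho'\otimes\chi)=0$. But $\varepsilon(\Pi'\otimes\chi)=-1$ by \eqref{signtwist}. This contradicts Theorem \ref{converse}(ii).
\end{proof}

\section{The \texorpdfstring{$p$}{p}-adic \texorpdfstring{$L$}{L}-function}\label{plf}

It remains to let $\ell$ vary.

\begin{proof}[Proof of Theorem \ref{thm1}]
Put $N=\sum N_i$. Let $\Lambda'$ be the set of $\ell\in\Lambda$ with $\ell>B$ for which every $T_i$ has an admissible element. For $\ell\in\Lambda'$, each $S(\Pi_i)$ has even dimension by Proposition \ref{parity}. So Theorem \ref{twisting}(2) provides sets $\mathcal B_{i,\ell}$. Let $\mathcal C_\ell$ be the union of the conjugates of $\bigcap_i\mathcal B_{i,\ell}$. It is an open and closed subset of $\ker\omega_\ell$.

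Suppose that $p\in\cP$ is different from $\ell$ and has a Frobenius element in $\mathcal C_\ell$. Then $\ell$ divides $p-1$, and $H^1_f(E,\rho_{\Pi_i,\ell}\otimes\chi)=0$ for all $i$ and all anticyclotomic $\chi$ of conductor $p$ and order $\ell$. By \eqref{signtwist} and Theorem \ref{converse}(i), every $L(1/2,\Pi_i\otimes\chi)$ is non-zero. So $p$ satisfies the conclusion of the theorem.

Let $\mathcal Y\subset G_E$ be the closure of the set of all Frobenius elements above primes of $\cP$. We claim that $\mathcal Y\setminus\bigcup_\ell\mathcal C_\ell$ has measure zero.

Let $E'/E$ be finite Galois, and let $U$ be a coset of $G_{E'}$ meeting $\mathcal Y$. Then Proposition \ref{admissible} applies to $U$. Put $c_0=4^{-N}/2$. Remove from $\Lambda_U$ the finitely many $\ell$ that are at most $B$, divide $[E':E]$, ramify in $E'$, or have $2r/(\ell-1)>c_0$.

Give $U$ its probability measure. The events $\ker\omega_\ell$ for $\ell\in\Lambda_U$ are independent, with probabilities $1/(\ell-1)$. By Proposition \ref{admissible} and Theorem \ref{twisting}(2), the probability of $\mathcal C_\ell$ is at least
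$$\Big(4^{-N}-\frac{2r}{\ell-1}\Big)\frac1{\ell-1}\geq\frac{c_0}{\ell-1}.$$
Let $f_y(g)$ be the number of $\ell\in\Lambda_U$ with $\ell\leq y$ and $g\in\mathcal C_\ell$. Let $s_y$ be the sum of $1/(\ell-1)$ over $\ell\in\Lambda_U$ with $\ell\leq y$. Since $\mathcal C_\ell\subset\ker\omega_\ell$, we have
$$\int_Uf_y\geq c_0s_y,\qquad\int_Uf_y^2\leq s_y^2+s_y.$$
As $s_y\to\infty$, the Cauchy--Schwarz inequality shows that $\bigcup_\ell\mathcal C_\ell$ has relative measure at least $c_0^2$ in $U$.

This bound is independent of $U$. By the density theorem for profinite groups, a set of positive measure has relative measure greater than $1-c_0^2$ in some coset. The claim follows.

Let $\epsilon>0$. For large $y$ the closed set $\mathcal Y\setminus\bigcup_{\ell\leq y}\mathcal C_\ell$ has measure less than $\epsilon$. It therefore lies in an open and closed, conjugation-invariant set of measure less than $\epsilon$. All but finitely many of the primes in $\cP$ for which the conclusion fails have their Frobenius elements in this set. By Chebotarev's theorem they have upper density at most $\epsilon$.
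\end{proof}

We now return to $\pi\times\sigma$. The main theorems of \cite{Dim} give, for every finite order anticyclotomic character $\chi$ of conductor $p^\beta$ with $\beta>0$,
\begin{equation}\label{interpolation}
\Big|\int_{\Gac}\chi\,d\cL_p(\ps)\Big|^2=\alpha^\star\cdot\frac{\Delta}{S_{\pi\times\sigma}}\cdot\frac{L(1/2,\pi\times(\sigma\otimes\chi))}{L(1,\pi,\mathrm{Ad})L(1,\sigma,\mathrm{Ad})}.
\end{equation}
They also show that $\cL_p(\Phi_\Omega)$ specialises to $\cL_p(\ps)$ up to a non-zero scalar. Here $\Delta$ and $S_{\pi\times\sigma}$ are non-zero constants. The factor $\alpha^\star$ is a non-zero multiple of the values at $1$ of the Whittaker functions of the test vectors at $p$.

For all but finitely many $p$ the local representation is an unramified principal series. We take as test vector the Iwahori-fixed eigenvector supported on the open Bruhat cell. Its Jacquet integral is a volume, so $\alpha^\star\neq0$.

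\begin{proof}[Proof of Theorem \ref{thm2}]
We first check that (i) is a case of (ii). The product $\Pi_1$ is automorphic by \cite{KS}. The exponents of $\pi_E$ interlace the negatives of those of $\sigma_E$. So three exponents of $\Pi_1$ are positive and three are negative, and the condition on $\lambda_1-\lambda_2$ says that they are distinct. Since $\pi_v\times\sigma_v$ is distinguished at every place, the local Gan--Gross--Prasad theorem \cite{GGP,BP} gives $\varepsilon(\Pi_1)=+1$. Thus $\Pi_1$ is definite by Lemma \ref{definite}, and it satisfies (Irr) by \cite{Xia}.

Assume (ii). For $p\in\cP$ outside a set of density zero, Theorem \ref{thm1} gives $\chi$ of conductor $p$ with
$$L(1/2,\pi\times(\sigma\otimes\chi))=\prod_iL(1/2,\Pi_i\otimes\chi)\neq0.$$
By \eqref{interpolation}, $\cL_p(\ps)$ is non-zero at $\chi$. Hence so is $\cL_p(\Phi_\Omega)$, which proves (a).

For the ordinary refinement, $\cL_p(\ps)$ is a measure. The map $\psi\mapsto\int\chi\psi\,d\cL_p(\ps)$ is then given by a bounded power series in one variable, which is non-zero at $\psi=1$. By Weierstrass preparation it has finitely many zeros, and (b) follows from \eqref{interpolation}.
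\end{proof}

\begin{remark}\label{examples}
Let $n$ and the weight be arbitrary. Suppose that $\pi_E$ is cuspidal and satisfies \textup{(Irr)}, and that $\sigma_E=\chi_1\boxplus\dots\boxplus\chi_n$ is a sum of Hecke characters. Then $\pi_E\boxtimes\sigma_E$ is the sum of the definite representations $\pi_E\otimes\chi_j$. Each has root number $+1$, by the local Gan--Gross--Prasad theorem and the multiplicity formula for $\sigma$. So Theorem \ref{thm2} applies as soon as none of them is self-dual.
\end{remark}

\begin{thebibliography}{KMSW14}
\small

\bibitem[AIP15]{AIP} F. Andreatta, A. Iovita and V. Pilloni, $p$-adic families of Siegel modular cuspforms, \emph{Ann. of Math.} 181 (2015).

\bibitem[AG17]{AG} H. Atobe and W. T. Gan, Local theta correspondence of tempered representations and Langlands parameters, \emph{Invent. Math.} 210 (2017).

\bibitem[BGGT14]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, Potential automorphy and change of weight, \emph{Ann. of Math.} 179 (2014).

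\bibitem[BC09]{BC} J. Bella\"iche and G. Chenevier, Families of Galois representations and Selmer groups, \emph{Ast\'erisque} 324 (2009).

\bibitem[BC11]{BCsign} J. Bella\"iche and G. Chenevier, The sign of Galois representations attached to automorphic forms for unitary groups, \emph{Compos. Math.} 147 (2011).

\bibitem[BD94]{BD} M. Bertolini and H. Darmon, Derived heights and generalized Mazur--Tate regulators, \emph{Duke Math. J.} 76 (1994).

\bibitem[BP16]{BP} R. Beuzart-Plessis, La conjecture locale de Gross--Prasad pour les repr\'esentations temp\'er\'ees des groupes unitaires, \emph{M\'em. Soc. Math. Fr.} 149 (2016).

\bibitem[BK90]{BK} S. Bloch and K. Kato, $L$-functions and Tamagawa numbers of motives, in \emph{The Grothendieck Festschrift I}, 1990.

\bibitem[Bra16]{Bra} R. Brasca, Eigenvarieties for cuspforms over PEL type Shimura varieties with dense ordinary locus, \emph{Canad. J. Math.} 68 (2016).

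\bibitem[Car12]{Car} A. Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, \emph{Duke Math. J.} 161 (2012); Monodromy and local-global compatibility for $l=p$, \emph{Algebra Number Theory} 8 (2014).

\bibitem[Cy94]{Cy} H. Carayol, Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet, \emph{Contemp. Math.} 165 (1994).

\bibitem[Cas95]{Cas} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem[Che04]{Che} G. Chenevier, Familles $p$-adiques de formes automorphes pour $\GL_n$, \emph{J. Reine Angew. Math.} 570 (2004).

\bibitem[CV07]{CV} C. Cornut and V. Vatsal, Nontriviality of Rankin--Selberg $L$-functions and CM points, in \emph{$L$-functions and Galois representations}, 2007.

\bibitem[Dim23]{Dim} X. Dimitrakopoulou, Anticyclotomic $p$-adic $L$-functions for Coleman families of $U_{n+1}\times U_n$, arXiv preprint, 2023.

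\bibitem[DJR20]{DJR} M. Dimitrov, F. Januszewski and A. Raghuram, $L$-functions of $\GL_{2n}$: $p$-adic properties and non-vanishing of twists, \emph{Compos. Math.} 156 (2020).

\bibitem[GGP12]{GGP} W. T. Gan, B. Gross and D. Prasad, Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups, \emph{Ast\'erisque} 346 (2012).

\bibitem[GI14]{GI} W. T. Gan and A. Ichino, Formal degrees and local theta correspondence, \emph{Invent. Math.} 195 (2014); The Gross--Prasad conjecture and local theta correspondence, \emph{Invent. Math.} 206 (2016).

\bibitem[GQT14]{GQT} W. T. Gan, Y. Qiu and S. Takeda, The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula, \emph{Invent. Math.} 198 (2014).

\bibitem[HKS96]{HKS} M. Harris, S. Kudla and W. Sweet, Theta dichotomy for unitary groups, \emph{J. Amer. Math. Soc.} 9 (1996).

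\bibitem[Her19]{Her} V. Hernandez, Families of Picard modular forms and an application to the Bloch--Kato conjecture, \emph{Compos. Math.} 155 (2019).

\bibitem[JZ20]{JZ} D. Jiang and L. Zhang, On the non-vanishing of the central value of certain $L$-functions: unitary groups, \emph{J. Eur. Math. Soc.} 22 (2020).

\bibitem[KMSW14]{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin and P.-J. White, Endoscopic classification of representations: inner forms of unitary groups, arXiv:1409.3731.

\bibitem[KV78]{KV} M. Kashiwara and M. Vergne, On the Segal--Shale--Weil representations and harmonic polynomials, \emph{Invent. Math.} 44 (1978).

\bibitem[KS02]{KS} H. Kim and F. Shahidi, Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$, \emph{Ann. of Math.} 155 (2002).

\bibitem[Kis03]{Kis} M. Kisin, Overconvergent modular forms and the Fontaine--Mazur conjecture, \emph{Invent. Math.} 153 (2003).

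\bibitem[LP11]{LP} M. Larsen and R. Pink, Finite subgroups of algebraic groups, \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem[Li92]{Li} J.-S. Li, Non-vanishing theorems for the cohomology of certain arithmetic quotients, \emph{J. Reine Angew. Math.} 428 (1992).

\bibitem[Liu23]{Liu} Y. Liu, Anticyclotomic $p$-adic $L$-functions for Rankin--Selberg product, arXiv:2306.07039.

\bibitem[Liu24]{LiuEig} Y. Liu, Bessel periods and Selmer groups over ordinary Rankin--Selberg eigenvariety, arXiv:2412.18881.

\bibitem[LTX24]{LTX} Y. Liu, Y. Tian and L. Xiao, Iwasawa's main conjecture for Rankin--Selberg motives in the anticyclotomic case, arXiv preprint, 2024.

\bibitem[MR07]{MR07} B. Mazur and K. Rubin, Finding large Selmer rank via an arithmetic theory of local constants, \emph{Ann. of Math.} 166 (2007).

\bibitem[MR18]{MR18} B. Mazur and K. Rubin, Diophantine stability, \emph{Amer. J. Math.} 140 (2018).

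\bibitem[MT87]{MT} B. Mazur and J. Tate, Refined conjectures of the ``Birch and Swinnerton-Dyer type'', \emph{Duke Math. J.} 54 (1987).

\bibitem[M\'in08]{Min} A. M\'inguez, Correspondance de Howe explicite: paires duales de type II, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008).

\bibitem[M{\oe}07]{Moe} C. M{\oe}glin, Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques, \emph{Pacific J. Math.} 233 (2007).

\bibitem[M{\oe}T02]{MoT} C. M{\oe}glin and M. Tadi\'c, Construction of discrete series for classical $p$-adic groups, \emph{J. Amer. Math. Soc.} 15 (2002).

\bibitem[Mok15]{Mok} C. P. Mok, Endoscopic classification of representations of quasi-split unitary groups, \emph{Mem. Amer. Math. Soc.} 235 (2015).

\bibitem[Nek15]{Nek} J. Nekov\'a\v{r}, Compatibility of arithmetic and algebraic local constants (the case $\ell\neq p$), \emph{Compos. Math.} 151 (2015).

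\bibitem[Nor87]{Nor} M. Nori, On subgroups of $\GL_n(\mathbb F_p)$, \emph{Invent. Math.} 88 (1987).

\bibitem[RY23]{RY} M. Radziwi{\l}{\l} and L. Yang, Non-vanishing of twists of $\GL_4(\A_\Q)$ $L$-functions, arXiv preprint, 2023.

\bibitem[Ser81]{Ser} J.-P. Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev, \emph{Publ. Math. IH\'ES} 54 (1981).

\bibitem[SU06]{SU} C. Skinner and E. Urban, Vanishing of $L$-functions and ranks of Selmer groups, in \emph{Proc. ICM 2006}, vol. II.

\bibitem[TY07]{TY} R. Taylor and T. Yoshida, Compatibility of local and global Langlands correspondences, \emph{J. Amer. Math. Soc.} 20 (2007).

\bibitem[Vat02]{Vat} V. Vatsal, Uniform distribution of Heegner points, \emph{Invent. Math.} 148 (2002).

\bibitem[Xia19]{Xia} Y. Xia, Irreducibility of automorphic Galois representations of low dimensions, \emph{Math. Ann.} 374 (2019).

\bibitem[Yam14]{Yam} S. Yamana, $L$-functions and theta correspondence for classical groups, \emph{Invent. Math.} 196 (2014).

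\end{thebibliography}

\end{document}
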